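\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Example}{Example}[section]
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}
\newcommand{\fin}{\hfill$\square$}

\begin{document}

\title{Life span and implosion for the hyperbolic\\ geometric flow on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the two-sphere every solution of the hyperbolic geometric flow with conformal initial velocity breaks down in finite time. We determine when and how this happens for all data near the round ones, without any symmetry. A metric released from rest has life span exactly $\ell/2\pi$, where $\ell$ is the length of its shortest closed geodesic. For a nonzero velocity the same formula holds with the least action of a simple closed magnetic geodesic. No shock forms. At the final time the metric vanishes at one point for each minimizing curve and is smooth everywhere else, and the whole sphere shrinks to a point only for Zoll data. For an open and dense set of these data the flow implodes at finitely many points, at a power rate given by the Floquet exponent of a minimizing curve.
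\end{abstract}

\section{Introduction}

Let $\mathscr M$ be a closed oriented surface with a Riemannian metric $g_0$. The \textit{hyperbolic geometric flow} of Kong and Liu \cite{kl} is the wave analogue of the Ricci flow,
\begin{equation}\label{hgf}
\frac{\partial^2g_{ij}}{\partial t^2}=-2R_{ij},\qquad g|_{t=0}=g_0,\qquad \frac{\partial g}{\partial t}\Big|_{t=0}=2b_0\,g_0 .
\end{equation}
Here the initial velocity is conformal and $b_0$ is a smooth function. The solution has the form $g=ug_0$, where
\begin{equation}\label{ueq}
u_{tt}=\triangle_{g_0}\ln u-2K_0
\end{equation}
and $K_0$ is the Gauss curvature of $g_0$. In isothermal coordinates this is the hyperbolic $SU(\infty)$ Toda equation. Its \textit{life span} $T$ is the largest time such that a smooth positive solution exists on $[0,T)\times\mathscr M$.

Kong, Liu and Xu \cite{klx} began the study of (\ref{hgf}) on surfaces. For data on the plane depending on one variable they gave a condition for global existence, and for simple waves they computed the time at which the scalar curvature $R$ tends to $+\infty$. On the sphere they observed that
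\begin{equation}\label{area}
\operatorname{Area}(g(t))=\operatorname{Area}(g_0)+2t\int b_0\,dA-4\pi t^2 ,
\end{equation}
so that $T<\infty$ for every $b_0$. This argument gives neither the time nor the nature of the singularity. The Ricci flow suggests that the sphere shrinks to a point, while the theory of quasilinear waves \cite{al,ch} suggests a shock. We show that near the round solutions the typical singularity is of a third kind.

Let $\mathscr M=S^2$. An \textit{orbit} of the datum $(g_0,b_0)$ is an oriented curve whose geodesic curvature, measured to the left, is $\kappa=-b_0$. These curves are the magnetic geodesics of the datum. A simple closed curve $\gamma$ with the disc $D$ on its left is an orbit exactly when it is critical for the \textit{action}
\[
\A(\gamma)=\operatorname{Length}(\gamma)+\int_Db_0\,dA .
\]
We call the datum \textit{round} if $K_0$ and $b_0$ are constant. Near a round datum the simple closed orbits form a nonempty compact set. Let $\ell=\ell(g_0,b_0)$ be their least action, and call those of action $\ell$ \textit{minimizing}. We shall prove the following formula.

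\begin{Theorem}\label{t1}
The set of round data has a $C^\infty$-open neighbourhood $\mathscr U$ such that, for every $(g_0,b_0)\in\mathscr U$,
\begin{equation}\label{main}
T=\frac{\ell}{2\pi}.
\end{equation}
In particular, if $b_0=0$, then $2\pi T$ is the length of the shortest closed geodesic of $g_0$. \fin
\end{Theorem}

Theorem \ref{t1} will be proved in Section 4. The next theorem describes the metric at the final time.

\begin{Theorem}\label{t2}
Let $(g_0,b_0)\in\mathscr U$.

{\rm (I)} As $t\to T$, $u(t,\cdot)$ converges uniformly to a continuous function $u_T\ge0$. The solution extends smoothly to $t=T$ on the set $\{u_T>0\}$.

{\rm (II)} The zeros of $u_T$ are in one-to-one correspondence with the minimizing orbits. In particular $u_T$ has a zero.

{\rm (III)} $u_T\equiv0$ if and only if the datum is Zoll, that is, all its orbits are simple and closed. \fin
\end{Theorem}

A closed orbit is \textit{nondegenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map.

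\begin{Theorem}\label{t3}
The data whose minimizing orbits are all nondegenerate are open and dense in $\mathscr U$, and also among the data of $\mathscr U$ with $b_0=0$. For such data $u_T$ has finitely many zeros. The linearized Poincar\'e map of each minimizing orbit $\gamma$ has eigenvalues $e^{\pm2\pi i\nu_\gamma}$ with $\frac12<\nu_\gamma<1$. With $\nu=\min_\gamma\nu_\gamma$, it holds that
\begin{equation}\label{rate}
C^{-1}(T-t)^{1/\nu}\le\min_{x\in S^2}u(t,x)\le C(T-t)^{1/\nu},\qquad 0\le t<T ,
\end{equation}
where $C$ depends on the datum. Moreover, $R$ is unbounded from below on $[0,T)\times S^2$. \fin
\end{Theorem}

Theorems \ref{t2} and \ref{t3} will be proved in Section 5. They show that the typical singularity is an implosion: the metric vanishes at isolated points while the total area stays positive. This behaviour persists under all small perturbations of $g_0$ and $b_0$, and the exponent varies continuously with the data. For example, an ellipsoid with semi-axes $1,1,c$, where $c$ is slightly larger than $1$, released from rest, implodes at its two poles at time $T=1$, with $\min u$ comparable to $(1-t)^c$.

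Earlier work on the life span in two space variables concerns small data on the plane. Kong, Liu and Wang \cite{klw} proved a lower bound, and Manakov and Santini \cite{ms} described wave breaking by an inverse scattering method. Smooth implosions are known for compressible fluids, where Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs} constructed them for radial data in a set of finite codimension. We know of no earlier exact life span, or stable implosion, for an open set of data of (\ref{ueq}).

Inserting (\ref{main}) into (\ref{area}) with $b_0=0$ gives
\begin{equation}\label{sys}
\operatorname{Area}(g_0)-\frac{\ell^2}{\pi}=\int_{S^2}u_T\,dA .
\end{equation}
Thus $\ell^2\le\pi\operatorname{Area}(g_0)$ near the round metric, with equality only for Zoll metrics. This inequality is due to Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs}, and its magnetic version to Benedetti and Kang \cite{bk}. We do not use their results; (\ref{sys}) identifies the deficit in the inequality as the area which survives the flow. It also shows that (\ref{main}) cannot hold for all metrics, since the inequality fails near the doubled equilateral triangle (see \cite{ck}). Our neighbourhood $\mathscr U$ is not explicit, and we do not continue the flow beyond $T$.

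The proof uses the integrability of (\ref{ueq}). Its Einstein--Weyl interpretation is due to Ward \cite{w}, and its formulation by a closed two-form appears in Takasaki and Takebe \cite{tt}. The use of holomorphic discs for Zoll surfaces and Lorentzian Einstein--Weyl spaces is due to LeBrun and Mason \cite{lm1,lm2}. The complex surface in which our discs lie is the magnetic transport twistor space of Bohr and Paternain \cite{bp}. We derive directly what we need from this theory. The new step is a uniform estimate for the discs as they degenerate, in which the inequality $2\pi t\le\ell$ supplies the sign that prevents shocks.

The paper is organized as follows. Section 2 attaches a disc to each point of space-time and expresses $u_t/u$ in terms of it. Section 3 contains the a priori estimates. The life span is computed in Section 4, and the singularities are analysed in Section 5.

\section{Characteristic discs and a continuation criterion}

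In this section $g$ is any smooth solution of (\ref{hgf}) on $[0,T)\times\mathscr M$. Put $b=u_t/(2u)$ and let $K$ be the Gauss curvature of $g(t)$. The equation then reads
\begin{equation}\label{beq}
b_t+2b^2=-K .
\end{equation}

Let $\mathscr N$ be the manifold of triples $(t,v,\alpha)$, where $v$ is a unit tangent vector for $g(t)$ and $\alpha\in\mathbb R$. Let $\mathscr N_t$ be its slice at time $t$, and let $v^\perp$ be the left normal of $v$. In an isothermal coordinate $z=z_1+iz_2$ write $g=\rho^2|dz|^2$ and $v=e^{i\theta}/\rho$. The forms
\[
\omega^1+i\omega^2=\rho e^{-i\theta}dz,\qquad \omega^3=d\theta+(\ln\rho)_{z_1}dz_2-(\ln\rho)_{z_2}dz_1
\]
are globally defined, and they satisfy
\begin{equation}\label{struct}
\begin{gathered}
d\omega^1=\omega^3\wedge\omega^2+b\,dt\wedge\omega^1,\qquad d\omega^2=-\omega^3\wedge\omega^1+b\,dt\wedge\omega^2,\\
d\omega^3\equiv-K\,\omega^1\wedge\omega^2\pmod{dt}.
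\end{gathered}
\end{equation}
Introduce
\[
\begin{gathered}
\Theta_0=\cosh\alpha\,\omega^1+i\sinh\alpha\,\omega^2,\qquad \Theta_1=\omega^3+i\,d\alpha+b\,\Theta_0,\\
\Theta_2=\cosh\alpha\,\omega^2-i\sinh\alpha\,\omega^1-dt,\qquad \Omega=\Theta_1\wedge\Theta_2 .
\end{gathered}
\]
Define a vector field $Z$ by
\[
dt(Z)=1,\quad\omega^1(Z)=\omega^3(Z)=0,\quad\omega^2(Z)=\frac1{\cosh\alpha},\quad d\alpha(Z)=-b\tanh\alpha .
\]
Along its trajectories
\begin{equation}\label{red}
\sinh\alpha(0)=\sinh\alpha(t)\,\exp\int_0^tb .
\end{equation}
Hence they exist on all of $[0,T)$, and following them to time $0$ defines a submersion $\Pi:\mathscr N\to\mathscr N_0$.

\begin{Lemma}\label{inv}
It holds that $\Omega=\Pi^*(\Omega|_{\mathscr N_0})$. \fin
\end{Lemma}

\pf By (\ref{struct}),
\begin{equation}\label{Om}
\Omega=d\Theta_0+b\,\omega^1\wedge\omega^2+dt\wedge(\omega^3+i\,d\alpha).
\end{equation}
Hence $d\Omega=(b_t+2b^2+K)\,dt\wedge\omega^1\wedge\omega^2=0$. Also $\Theta_1(Z)=\Theta_2(Z)=0$, so $\iota_Z\Omega=0$. \done

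\begin{Lemma}\label{orb}
On $\{\alpha=0\}$ the flow of $Z$ carries the tangent vectors of an orbit $\gamma$ of $(g_0,b_0)$ to those of an orbit $\gamma_t$ of $(g(t),b(t))$. The $g(t)$-length element of $\gamma_t$ is $\exp(2\int_0^tb)$ times the $g_0$-length element of $\gamma$. As long as $\gamma_t$ is simple and bounds a disc on its left, its action at time $t$ equals $\A(\gamma)-2\pi t$. \fin
\end{Lemma}

\pf Let $X$ generate the orbits at time $t$, so that $(\omega^1,\omega^2,\omega^3)(X)=(1,0,-b)$, and put $\mathrm{vol}=\omega^1\wedge\omega^2\wedge\omega^3$. On $\mathscr N_t\cap\{\alpha=0\}$ we have $\Omega=-\iota_X\mathrm{vol}$. On $\mathscr N_t$ the form $\Omega\wedge\bar\Omega$ is a constant multiple of $d(\sinh^2\alpha)\wedge\mathrm{vol}$. By Lemma \ref{inv} and (\ref{red}), the flow on $\{\alpha=0\}$ therefore preserves $\iota_X\mathrm{vol}$ and multiplies $\mathrm{vol}$ by $\exp(2\int_0^tb)$. This proves the first two assertions.

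Since $\gamma_t$ is critical, only the change of $(g,b)$ contributes to the derivative of its action. By (\ref{beq}) and the Gauss--Bonnet formula this derivative is
\[
\int_{\gamma_t}b\,ds+\int_{D}(b_t+2b^2)\,dA=-\int_{\gamma_t}\kappa\,ds-\int_DK\,dA=-2\pi .
\]
This proves the last assertion. \done

Fix a point $p=(t,x)$ with $t>0$ and an isothermal coordinate at $x$. The \textit{characteristic disc} of $p$ is the map
\[
\Gamma_p(\sigma,\tau)=\Pi(t,\ z=x,\ \theta=\sigma,\ \alpha=\tau),\qquad\sigma\in\mathbb R/2\pi\mathbb Z,\quad\tau\ge0 .
\]
We pull back functions and forms of $\mathscr N_0$ by $\Gamma_p$ without changing their names. The same formula defines $\Gamma_p$ for $\tau<0$; then $v$ is even in $\tau$ and $\alpha$ is odd. On the cylinder we use the flat metric, $w=\sigma+i\tau$, and $*d\sigma=d\tau$. Put
\[
\beta=\beta_1d\sigma+\beta_2d\tau=\cosh\alpha\,\omega^1,\qquad
\psi=\frac{\sinh\alpha}{\sqrt{u(p)}\,\sinh\tau},\qquad
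J=\frac{\sinh\alpha}{\cosh^3\alpha}|\beta|^2 .
\]
By (\ref{red}), $\psi$ is smooth, positive and even in $\tau$.

In the variable $\mu=e^{-\alpha+i\theta}$ the field $Z$ is smooth across $\mu=0$, and
\[
\dot z=\frac{2i\mu}{\rho(1+|\mu|^2)},\qquad\dot\mu=\mu\,(b+O(|\mu|)).
\]
So, with $\zeta=e^{iw}$, the disc is smooth at $\zeta=0$, and
\begin{equation}\label{centre}
z=x-\frac{2it\,\zeta}{\rho(t,x)}+O(|\zeta|^2),\qquad\mu=\frac{\zeta}{\sqrt{u(p)}}+O(|\zeta|^2).
\end{equation}
In particular $\psi-1$, $d\psi$ and $\beta-t\,d\sigma$ are $O(e^{-\tau})$, locally uniformly in $p$.

\begin{Lemma}\label{disc}
On a characteristic disc it holds that
\begin{equation}\label{frame}
\omega^1=\frac{\beta}{\cosh\alpha},\qquad\omega^2=\frac{\sinh\alpha}{\cosh^2\alpha}*\beta,\qquad\omega^3=-*d\alpha-\frac{b_0\,\beta}{\cosh^2\alpha},
\end{equation}
\begin{equation}\label{betaeq}
\dv(\tanh^2\alpha\;\beta)=0,\qquad d\beta=-b_0J\,d\sigma\wedge d\tau,
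\end{equation}
\begin{equation}\label{alphaeq}
\triangle\alpha=\Big(K_0+\frac{db_0(v^\perp)}{\cosh\alpha}+\frac{b_0^2}{\cosh^2\alpha}\Big)J+\frac{2b_0\sinh\alpha}{\cosh^3\alpha}(\alpha_\sigma\beta_2-\alpha_\tau\beta_1).
\end{equation}
\fin
\end{Lemma}

\pf The vector $\partial_\theta+i\partial_\alpha$ lies in the kernel of $\Omega$. By Lemma \ref{inv}, its image under $\Pi$ lies in the kernel of $\Omega|_{\mathscr N_0}$. Thus on the disc
\[
\Theta_1=q_1\,dw,\qquad\Theta_2=q_2\,dw
\]
for some functions $q_1,q_2$. This is (\ref{frame}), and it gives $\omega^1\wedge\omega^2=J\,d\sigma\wedge d\tau$. Since $\Omega$ vanishes on the disc, the imaginary and real parts of (\ref{Om}) give (\ref{betaeq}). Inserting (\ref{frame}) into $d\omega^3=-K_0\,\omega^1\wedge\omega^2$ gives (\ref{alphaeq}). \done

Let $C_p$ be the closed curve $\sigma\mapsto z(\sigma,0)$, in which the backward light cone of $p$ meets the initial surface. If $\beta_1>0$, then by (\ref{frame}) it is immersed with unit tangent $v$. Its arc length $s$ and its curvature $\kappa$ satisfy
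\begin{equation}\label{bdry}
ds=\beta_1\,d\sigma,\qquad(\kappa+b_0)\,ds=\alpha_\tau\,d\sigma=\sqrt{u(p)}\,\psi\,d\sigma .
\end{equation}

\begin{Lemma}\label{bform}
Suppose that $\beta_1>0$ on the disc of $p$. As $t$ increases with $x$ fixed, $C_p$ moves to its right with normal speed $1/\alpha_\tau>0$. Moreover,
\begin{equation}\label{fp}
b(p)=\frac1t-h(0)+\int_0^1\frac{h(\tau)-h(0)}{\tau^2}\,d\tau+\int_1^\infty\frac{h(\tau)}{\tau^2}\,d\tau,
\end{equation}
where $h$ is the smooth even function
\[
h(\tau)=\frac1{2\pi}\int_0^{2\pi}\frac{\tau^2}{\sinh^2\alpha}\,\re\frac{\beta_1+i\beta_2}{(\beta_1-i\beta_2)^2}\,d\sigma .
\]
\fin
\end{Lemma}

\pf Evaluate the forms of $\mathscr N_0$ on the variation of the disc, and put $V_j=\Theta_j(\partial_t\Gamma_p)$. On $\{z=x\}\subset\mathscr N$ we have $\Omega=dt\wedge dw$, so Lemma \ref{inv} gives
\begin{equation}\label{wr}
V_1q_2-V_2q_1=1 .
\end{equation}
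By (\ref{frame}),
\[
q_2=-i\tanh\alpha\,(\beta_1-i\beta_2),\qquad q_0:=\Theta_0(\partial_{\bar w})=\frac{\beta_1+i\beta_2}{2\cosh^2\alpha}.
\]
At $\tau=0$ we have $q_2=0$ and $q_1=\alpha_\tau$. Hence $\omega^2(\partial_t\Gamma_p)=V_2=-1/\alpha_\tau$, which is the first assertion.

On $\mathscr N_0$, (\ref{struct}) gives $d\Theta_2=\Theta_0\wedge\Theta_1$. Evaluating this on $(\partial_{\bar w},\partial_w)$ and on $(\partial_{\bar w},\partial_t)$, we get
\begin{equation}\label{dbar}
\partial_{\bar w}q_2=q_0q_1,\qquad\partial_{\bar w}V_2=q_0V_1 .
\end{equation}
By (\ref{wr}), $\partial_{\bar w}(V_2/q_2)=q_0/q_2^2$. Therefore the mean $I(\tau)$ of $\im(V_2/q_2)$ over $\sigma$ satisfies $I'=h/\tau^2$. Reflection in $\tau$ conjugates $V_2$ and $q_2$, so $I$ is odd, and $I=-h(0)/\tau+O(\tau)$. Finally, $\Theta_2$ is a multiple of $dz-\mu^2d\bar z$, so (\ref{centre}) gives
\[
\lim_{\tau\to\infty}V_2/q_2=\lim_{\tau\to\infty}z_t/z_\sigma=i\,(b(p)-1/t).
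\]
Integrating $I'$ proves (\ref{fp}). \done

A bound on $b$ is all that is needed for regularity.

\begin{Lemma}\label{cont}
Let $T<\infty$, and suppose that $\ln u$ and $b$ are bounded on $[0,T)\times U$, where $U$ is open. Then $u$ extends smoothly to $[0,T]\times U$. \fin
\end{Lemma}

\pf Put $\phi=\ln u$. For $k\ge1$, differentiating (\ref{ueq}) in time gives
\[
e^\phi\partial_t^{k+2}\phi-\triangle_{g_0}\partial_t^k\phi=e^\phi R_k ,
\]
where $R_k$ is a linear combination of products $\prod_i\partial_t^{j_i}b$ with $\sum j_i\le k$. Apply the Gagliardo--Nirenberg inequalities in the variable $t$ alone. Since $b$ is bounded, for $x\in U$ and $T/2\le t'<T$ we obtain
\begin{equation}\label{gn}
\int_0^{t'}R_k(t,x)^2\,dt\le C+C\int_0^{t'}(\partial_t^{k+1}\phi)(t,x)^2\,dt .
\end{equation}
Take a small closed ball in $U$ with centre $x_0$ and radius $2a$, and put $\vartheta(x)=T+\varepsilon(a^2-d(x,x_0)^2)$ on it. For small $\varepsilon$ the graph of $\vartheta$ is spacelike and $\vartheta\ge T/2$. Let $E_k(t)$ be the integral of $e^\phi(\partial_t^{k+1}\phi)^2+|\nabla\partial_t^k\phi|^2$ over $\{\vartheta>t\}$. The lateral boundary of the region below the graph lies in $t\le T-3\varepsilon a^2$, where the solution is smooth. The energy identity and (\ref{gn}) therefore give $E_k(t)\le C+C\int_0^tE_k$.

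Thus all time derivatives of $\phi$ are bounded in $H^1$ near $x_0$. Since $\triangle_{g_0}\partial_t^k\phi=\partial_t^{k}(\partial_t^2e^\phi+2K_0)$, interior elliptic estimates bound them in $H^2$, and then by induction in every Sobolev space. \done

\section{A priori estimates near the round solution}

Near a round datum, two orbits which follow the same circle for a full turn either cross or coincide, by Sturm comparison. Applied to consecutive turns of one orbit, this shows that the simple closed orbits are exactly those which close after one turn. For $b_0=0$ it follows that $\ell$ is the length of the shortest closed geodesic.

The round solution $u=1+2b_0t-K_0t^2$ is at rest at the time $b_0/K_0$, which may be negative. Nearby solutions are smooth up to that time. By Lemma \ref{orb}, restarting them there preserves the simple closed orbits and their Poincar\'e maps, and changes $T$ and $\ell/2\pi$ by the same amount. After scaling, it therefore suffices to prove our theorems near the datum $(g_{S^2},0)$, where $g_{S^2}$ is the unit round metric. We assume this from now on. The reference solution has
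\begin{equation}\label{round}
u=1-t^2,\qquad\psi=1,\qquad\beta=t\,d\sigma .
\end{equation}

\begin{Lemma}\label{mp}
Simple closed orbits exist, and $\ell\to2\pi$ as the datum tends to $(g_{S^2},0)$. Let $c_1>0$ be small. If the datum is close enough to $(g_{S^2},0)$, and a path of curves $\gamma^c$, $|c|\le c_1$, is $C^1$-close enough to the parallels at signed distance $c$ from a great circle, then $\max_c\A(\gamma^c)\ge\ell$. \fin
\end{Lemma}

\pf A curve $C^1$-close to an oriented great circle is, in exactly one way, the graph of a small latitude function $c+y$ over the equator of a pole $q\in S^2$, with $c$ constant and $y$ orthogonal to $1,\cos,\sin$. For the round datum the second variation is $\int(y'^2-y^2)-2\pi c^2$. So for nearby data $\A$ is strictly concave in $c$ and strictly convex in $y$ on a fixed $C^1$-neighbourhood of zero. By the implicit function theorem it has a unique critical point $(c(q),y(q))$, which tends to zero with the perturbation. Let $\mathcal L(q)$ be the critical value.

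This is the usual Lyapunov--Schmidt reduction. The Euler--Lagrange expression of the curve $(q,c(q),y(q))$ is a combination of $\cos$ and $\sin$, and it vanishes exactly when $d\mathcal L(q)=0$. Hence $\ell=\min\mathcal L\to2\pi$. Along the given path, the constant part of the latitude minus $c(q)$ changes sign. Where it vanishes, convexity gives $\A\ge\mathcal L(q)\ge\ell$. \done

Along a curve put $\hat\kappa=\kappa+b_0$ and $\K=K_0+db_0(v^\perp)+b_0^2$. If a simple closed curve of bounded curvature is displaced along its right normal by $y(s)$, its action changes by
\begin{equation}\label{second}
\int\hat\kappa\,\big(y+\tfrac12b_0y^2\big)\,ds+\frac12\int(y'^2-\K y^2)\,ds+O(\|y\|_{C^1}^3).
\end{equation}

We now set up the continuity argument. For a point $p=(t,x)$ write $u=u(p)$ and
\[
\tau_0=-\tfrac12\ln u,\qquad r=\tau_0-\tau,\qquad r_+=\max(r,0).
\]
When $u$ is small, the part $r\ge0$ of the disc is a long cylinder on which $\alpha$ is small. Let $\lambda\in(0,\frac15]$ be a constant, to be fixed below.

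\begin{Definition}
Let $\Lambda_0(p)\in[1,\infty]$ be the least number such that, with $\Lambda=\Lambda_0e^{\lambda r_+}$, the inequalities
\begin{equation}\label{tame}
u\le\frac{\Lambda_0}2,\qquad\psi,\ \beta_1\ge\Lambda^{-1},\qquad\psi,\ |d\psi|,\ |\beta|\le\Lambda,\qquad\Big|\int_0^\tau\beta_2\,d\tau\Big|\le\pi\Lambda_0
\end{equation}
hold on the disc of $p$. We call $p$ \textit{tame} if $\Lambda_0(p)\le2$. \fin
\end{Definition}

By (\ref{centre}), $\Lambda_0$ depends continuously on $p$ and on the solution. At tame points we take $\Lambda=2e^{\lambda r_+}$.

\begin{Lemma}\label{reg}
At a tame point, $|\nabla^k\psi|+|\nabla^k\beta|\le C_k\Lambda^{N_k}$ for all $\tau\ge0$. Here $N_k$ depends only on $k$, and $C_k$ only on $k$ and finitely many derivatives of the datum. \fin
\end{Lemma}

\pf For $r\le-1$, (\ref{betaeq})--(\ref{alphaeq}) prescribe the Laplacian of the bounded function $\alpha+r$, and the divergence and curl of $\beta$, with bounded right-hand sides. Interior estimates apply.

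For $r\ge-2$ the function $\alpha$ is bounded. Near a circle $\tau=\tau_*\ge1$ put $\hat\alpha=e^{\tau_0-\tau_*}\alpha$. Near $\tau=0$ put $\hat\alpha=e^{\tau_0}\alpha/\tau$, and regard everything as defined on $S^1\times\mathbb R^3$, with $\tau=|\xi|$, $\xi\in\mathbb R^3$. By parity $\hat\alpha$, $\beta$ and $v$ are smooth there. The four-dimensional Laplacian of $\alpha/\tau$ is $\tau^{-1}\triangle\alpha$, the four-dimensional divergence of $\beta$ is $\tau^{-2}\dv(\tau^2\beta)$, and $\tau\,d\tau=\xi\cdot d\xi$.

In both cases (\ref{frame})--(\ref{alphaeq}) express $\triangle\hat\alpha$, $\dv\beta$, $d\beta$ and $\omega^j$ as polynomials in $\hat\alpha^{\pm1}$, $\nabla\hat\alpha$ and $\beta$. Their coefficients are smooth functions of the position, of $\alpha^2$ and of $v$. By (\ref{tame}) these polynomials are bounded by a power of $\Lambda$. Interior $L^q$ estimates give H\"older bounds for $\nabla\hat\alpha$ and $\beta$. Each application of the Schauder estimates then gains one derivative, with a bound which is polynomial in the previous ones. \done

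Below, $N$ denotes exponents independent of $\lambda$. Only finitely many occur, and we fix $\lambda$ so that $N\lambda\le\frac12$ for all of them.

\textit{In the rest of this section $p$ is tame and $2\pi t\le\ell$.} We write $o(1)$, or an arrow, for limits along any sequence of such points for which the datum tends to $(g_{S^2},0)$ and $t\to1$. The constants $C$ are uniform. Our aim is to prove that $\Lambda_0(p)\to1$.

\begin{Lemma}\label{top}
We have $u\to0$. For each fixed $r_1$, the quantities $\psi-1$, $d\psi$ and $\beta-d\sigma$ tend to zero uniformly on $\{r\le r_1\}$, and $\int_{r\le r_1}|\beta_2|\,d\tau\to0$. The curve $C_p$ is simple, its $C^1$-distance from the equator with pole $x$ tends to zero, and
\begin{equation}\label{act}
\A(C_p)=2\pi t .
\end{equation}
\fin
\end{Lemma}

\pf For $r\le-1$ the quantities $\triangle\alpha$, $\dv\beta$ and $d\beta$ are $O(e^{2r})$. So, in the coordinate $e^{\tau_0}\zeta$, the function $\alpha+r$ has bounded Laplacian and $\beta_1-i\beta_2$ has bounded $\bar\partial$-derivative. Their values at the centre are $0$ and $t$. Hence
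\begin{equation}\label{topdecay}
|\alpha+r|+|d(\alpha+r)|+|\beta-t\,d\sigma|\le Ce^{r/2}\qquad(r\le-2).
\end{equation}
By Lemma \ref{reg}, a subsequence of $(\alpha,\beta)$ converges smoothly on compact sets in the variables $(\sigma,r)$. The limit solves (\ref{betaeq})--(\ref{alphaeq}) with $K_0=1$ and $b_0=0$. For this limit $q_1=\alpha_\tau+i\alpha_\sigma$, and (\ref{alphaeq}) says that $\partial_{\bar w}q_1=-q_0q_2$. By (\ref{dbar}), $\Phi=q_1^2+q_2^2$ is holomorphic. By (\ref{topdecay}) and $t\to1$, it vanishes at $\tau=\infty$.

If $\tau_0$ stayed bounded, $\Phi$ would be holomorphic on a disc, zero at the centre, and equal to $\alpha_\tau^2>0$ on the boundary. This is impossible, so $u\to0$. The limit is thus defined on the whole cylinder. There $\Phi$ is bounded, by (\ref{tame}), and hence zero. So $q_2=-iq_1$, that is, $\beta=-*d\ln\sinh\alpha$. As $d\beta=0$, the function $\ln\psi=\ln(2\sinh\alpha)+r$ is harmonic. It grows at most linearly and tends to zero at one end. Therefore $\psi=1$ and $\beta=d\sigma$. Together with (\ref{topdecay}) this proves the assertions on $\psi$ and $\beta$.

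Since $J\le Ce^{-|r|/2}$, we have $\iint J\to2\pi\int_0^\infty\cosh^{-2}\alpha\,d\alpha=2\pi$. By Stokes' formula and (\ref{betaeq}), the length $L$ of $C_p$ satisfies $L+\iint b_0J=2\pi t$, so $L\to2\pi$. By (\ref{bdry}), $0<\hat\kappa\le\sqrt u\,\Lambda^2\to0$. Thus $C_p$ is close to a great circle traversed once. The two-chain swept out by $z$ is the disc to the left of $C_p$ plus an integer multiple of $S^2$. Its area is $\iint J$, so the multiple is zero, and (\ref{act}) follows.

The leaves of $\beta=0$ are graphs over $\tau$ of slope at most $\Lambda^2$. Along them $\omega^1=0$ and
\begin{equation}\label{leaf}
|\omega^2|+|\omega^3|\le Ce^{-r}\Lambda^N|d\tau|\qquad(r\ge-2).
\end{equation}
Their images leave $C_p$ along $v^\perp$ and end at $x$. By (\ref{topdecay}), (\ref{leaf}) and dominated convergence, the total curvature of these images tends to $0$, and their length tends to $\int_0^\infty d\alpha/\cosh\alpha=\pi/2$. This locates the pole. \done

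We next linearize the equations on the long cylinder. Let $Y(s)\in\mathbb R^2$ solve the Jacobi equation along $C_p$,
\[
Y''+\K(s)Y=0,\qquad Y(0)=(1,0),\quad Y'(0)=(0,1).
\]
Then $\det(Y,Y')=1$ and $Y(s+L)=e^{2\pi B}Y(s)$, where $B$ is trace-free and $B\to0$. After multiplying $Y$ by a rotation we may assume that
\begin{equation}\label{B}
B=\begin{pmatrix}0&h_2\\-h_1&0\end{pmatrix},\qquad h_1\le h_2 .
\end{equation}
If $f(s+L)=e^{2\pi B}f(s)$, then $y=\det(f,Y)$ is periodic and
\begin{equation}\label{index}
\int_0^L(y'^2-\K y^2)\,ds=\int_0^L\big(\det(f',Y)^2-\det(f,f')\big)\,ds .
\end{equation}
Indeed, the two integrands differ by the derivative of $y\det(f,Y')$.

Extend the arc length to the universal cover of the cylinder by $s(\sigma,\tau)=s(\sigma,0)+\int_0^\tau\beta_2\,d\tau$, and put
\[
F=\tanh\alpha\;Y(s).
\]
Then $F(\sigma+2\pi,\tau)=e^{2\pi B}F(\sigma,\tau)$ and $F(\sigma,0)=0$. On the boundary,
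\begin{equation}\label{Ftau}
F_\tau\,d\sigma=\hat\kappa\,Y\,ds .
\end{equation}
Shift $\sigma$ by a bounded amount so that $F(0,\tau_0)$ is a positive multiple of $(1,0)$. All estimates below are for $|\sigma|\le4\pi$. There $s$ is bounded, by the last inequality of (\ref{tame}), so $Y$ is within $o(1)$ in $C^1$ of a uniformly rotating unit vector.

\begin{Lemma}\label{neck}
Let $\mathbf d=(d_1,d_2)$ be the mean of $e^{-\sigma B}F_\tau(\sigma,0)$. There is $\mathbf a\in\mathbb C^2$ such that $\mathbf a_0:=e^{(1-iB)\tau_0}\mathbf a\to(1,-i)$, and such that
\[
F^0=e^{\sigma B}\Big\{\re\big(e^{i\sigma}\sinh((1-iB)\tau)\,\mathbf a\big)+\int_0^\tau\cos(B\tau')\,d\tau'\;\mathbf d\Big\}
\]
satisfies, together with first derivatives,
\begin{equation}\label{approx}
\frac{F-F^0}{\sqrt u\,\sinh\tau}=O(e^{-r/2})\qquad(1\le r\le\tau_0).
\end{equation}
\fin
\end{Lemma}

\pf Let $r\ge0$. By (\ref{betaeq}), $\beta=ds+\chi\,d\sigma$ with $\chi=\int_0^\tau b_0J\,d\tau$. By Lemma \ref{reg},
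\begin{equation}\label{chi}
|\chi|+|\chi_\sigma|=o(1)\,e^{-r}\Lambda^N,\qquad\alpha+|d\alpha|\le Ce^{-r}\Lambda^N .
\end{equation}
Follow a leaf of $\beta=0$ down to the boundary. By (\ref{leaf}) and (\ref{chi}), both $v$ and $s$ change by $O(e^{-r}\Lambda^N)$. So the coefficient of $J$ in (\ref{alphaeq}) is $\K(s)+O(e^{-r}\Lambda^N)$. Now
\[
\triangle F=\big(\triangle\tanh\alpha-\K(s)\tanh\alpha\,|ds|^2\big)Y-\frac{\partial_\sigma(\chi\tanh^2\alpha)}{\tanh\alpha}\,Y' .
\]
The leading terms in the first bracket cancel by (\ref{alphaeq}). Hence
\begin{equation}\label{source}
|\triangle F|\le Ce^{-r}\Lambda^N\tanh\alpha\le C\min(\tau,1)\,e^{-3r/2}.
\end{equation}

Write $e^{-\sigma B}F=\sum_nG_n(\tau)e^{in\sigma}$. Then $G_n(0)=0$, and $G_n''-(n-iB)^2G_n$ is the $n$-th Fourier coefficient of $e^{-\sigma B}\triangle F$. Define $\mathbf a$ by $(1-iB)\mathbf a=2G_1'(0)$. For $|n|\le1$, Duhamel's formula from $\tau=0$ shows that $G_n$ differs from the corresponding coefficient of the harmonic function $F^0$ by $O(e^{-3r/2})$, because $1+|B|<\frac54$.

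The $L^2$-norm $G(\tau)$ of the remaining modes satisfies $G''\ge3G-Ce^{-3r/2}$ in the weak sense, with $G(0)=0$ and $G(\tau_0)\le C$. Since $3>\frac94$, the maximum principle gives $G\le Ce^{-3r/2}$. Now (\ref{approx}) follows from (\ref{source}) and interior estimates. Near $\tau=0$ these are applied to $(F-F^0)/\tau$ in four dimensions, as in Lemma \ref{reg}.

For fixed $r$, Lemma \ref{top} gives $F\to\tanh\alpha\,(\cos\sigma,\sin\sigma)$ with $\sinh\alpha=\frac12e^{-r}$. Comparing first Fourier coefficients in (\ref{approx}), we get $\limsup|\mathbf a_0-(1,-i)|\le Ce^{-r/2}$. Since $r$ is arbitrary, the proof is complete. \done

Although $B$ is small, $B\tau_0$ need not be. If $B$ had the wrong sign, or if $\mathbf d$ were too large, $F^0_\tau$ could vanish on the boundary, and the normal speed in Lemma \ref{bform} would become infinite. The next lemma excludes both possibilities, and it is the only step which uses $2\pi t\le\ell$. Put
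\[
m=\int_{C_p}\hat\kappa\,ds,\qquad h_j^+=\max(h_j,0).
\]
By (\ref{bdry}) and (\ref{tame}),
\begin{equation}\label{msmall}
0<m\le Cu^{2/5}.
\end{equation}

\begin{Lemma}\label{sign}
It holds that $\ell-2\pi t\le Cm^2$, and for $\{j,k\}=\{1,2\}$,
\begin{equation}\label{hd}
h_j\ge-Cm^{2/3},\qquad|d_k|\le Cm\,(h_j^++m^{2/3})^{1/2}.
\end{equation}
\fin
\end{Lemma}

\pf For $\mathbf c\in\mathbb R^2$ with $|\mathbf c|\le m^{2/3}$, put $f(s)=e^{2\pi sB/L}\mathbf c$ and $y=\det(f,Y)$. By (\ref{Ftau}) and (\ref{index}),
\begin{align*}
\int\hat\kappa\,y\,ds&=2\pi\det(\mathbf c,\mathbf d)+O(m|B\mathbf c|),\\
\frac12\int(y'^2-\K y^2)\,ds&=\pi\det(B\mathbf c,\mathbf c)+O(|B\mathbf c|^2).
\end{align*}
Also $\int\K y\,ds=\int(y''+\K y)\,ds=O(|B\mathbf c|)$.

Displace $C_p$ by $y+c$, where $|c|\le c_1$. If $c_1$ is a small fixed number, the terms of (\ref{second}) containing $c$ add up to at most $C(m+|B\mathbf c|)|c|-c^2$. The remaining errors are $O(m|\mathbf c|^2+|\mathbf c|^3)=O(m^2)$. Lemma \ref{mp} and (\ref{act}) now give
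\[
0\le\ell-2\pi t\le2\pi\det(\mathbf c,\mathbf d)+\pi\det(B\mathbf c,\mathbf c)+C(m^2+|B\mathbf c|^2).
\]
Taking $\mathbf c=0$ proves the first assertion. Next take $\mathbf c$ of length $\varrho$ on the $j$-th axis, with the sign which makes the linear term nonpositive. We obtain
\[
2\pi\varrho\,|d_k|\le(\pi h_j+Ch_j^2)\varrho^2+Cm^2 .
\]
Since $h_j\to0$, the choices $\varrho=m^{2/3}$ and $\varrho=m(h_j^++m^{2/3})^{-1/2}$ give (\ref{hd}). \done

Define $P(r)$, $Q(r)$ and the matrix $S(r)$ by
\begin{equation}\label{PQ}
P'=h_2^+Q,\quad Q'=h_1^+P,\quad P(0)=Q(0)=1,\qquad S=\operatorname{diag}(P,Q).
\end{equation}
Since $P^2-Q^2$ is nondecreasing and $h_2^+Q^2-h_1^+P^2$ is constant, for $r\ge0$ we have
\begin{equation}\label{PQineq}
1\le Q\le P\le e^{h_2^+r},\qquad h_1^+P^2\le h_2^+Q^2 .
\end{equation}
Write $P_0=P(\tau_0)$, $Q_0=Q(\tau_0)$ and $S_0=S(\tau_0)$. Note that $P_0\le u^{-o(1)}$.

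\begin{Lemma}\label{close}
We have $m\le C\sqrt u\,P_0$. For $1\le r\le\tau_0$,
\begin{equation}\label{shape}
F=\sqrt u\,\sinh\tau\;S(r)\,\big\{(\cos\sigma,\sin\sigma)+o(1)+O(e^{-r/2})\big\},
\end{equation}
where the errors are measured in $C^1$ and $o(1)$ is uniform in $r$. Moreover, $\Lambda_0(p)\to1$. \fin
\end{Lemma}

\pf By (\ref{msmall}), (\ref{hd}) and (\ref{PQineq}), the matrices $S^{-1}S'$ and $\tilde B=S^{-1}BS$ tend to zero uniformly on $[0,\tau_0]$.

Write $e^{iBr}\mathbf a_0=(\tilde P,-i\tilde Q)$. If $h_1\ge0$, then $(\tilde P,\tilde Q)$ solves the system in (\ref{PQ}) with initial values $1+o(1)$. The fundamental matrix of that system has nonnegative entries, so
\begin{equation}\label{a}
S(r)^{-1}e^{iBr}\mathbf a_0=(1,-i)+o(1)\qquad(0\le r\le\tau_0).
\end{equation}
In general, replacing $h_j$ by $h_j^+$ changes $e^{iBr}$ by at most $Cm^{2/3}\tau_0u^{-o(1)}=o(1)$, so (\ref{a}) still holds. In particular $|\mathbf a|\le C\sqrt u\,P_0$.

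By (\ref{Ftau}) and (\ref{approx}), $m\le C(|\mathbf a|+|\mathbf d|+u^{3/4})$. By (\ref{hd}), $|\mathbf d|=o(m)$. This proves the bound on $m$ and shows that $d_1=o(\sqrt u\,P_0)$. For the other component, (\ref{PQineq}) gives
\[
|d_2|\le C\sqrt u\,P_0\big((h_1^+)^{1/2}+m^{1/3}\big)\le C\sqrt u\,\big((h_2^+)^{1/2}Q_0+P_0m^{1/3}\big)=o(\sqrt u\,Q_0).
\]
Hence $|S(r)^{-1}\mathbf d|=o(1)\sqrt u\,e^{o(1)\tau}$, and the contribution of $\mathbf d$ to the braces in (\ref{shape}) is $o(1)$. The contribution of $\mathbf a$ is
\[
e^{\sigma\tilde B}\re\Big(e^{i\sigma}\,\frac{1-e^{-2(1-i\tilde B)\tau}}{1-e^{-2\tau}}\,S^{-1}e^{iBr}\mathbf a_0\Big)=(\cos\sigma,\sin\sigma)+o(1).
\]
Both estimates may be differentiated once, because $S^{-1}S'$ and $\tilde B$ are $o(1)$. Together with (\ref{approx}) they prove (\ref{shape}).

It remains to improve (\ref{tame}). We have
\[
\psi=\frac{\cosh\alpha\,|F|}{|Y|\sqrt u\,\sinh\tau},\qquad\beta=\frac{|Y|^2\det(F,dF)}{|F|^2}+\chi\,d\sigma .
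\]
Let $r_1$ be large. By (\ref{shape}) and (\ref{chi}), for $r\ge r_1$,
\[
\psi,\ \beta_1\ge(CP)^{-1},\qquad\psi,\ |d\psi|,\ |\beta|\le CP^2 ,
\]
and there $CP^2\le Ce^{o(1)r}\le e^{\lambda r}$. A positive diagonal matrix turns a vector by less than $\pi/2$. So by (\ref{shape}) the oscillation of $s$ on a segment $\{\sigma=\mathrm{const},\ r\ge r_1\}$ is at most $\pi+o(1)+O(e^{-r_1/2})$. The region $r\le r_1$ is covered by Lemma \ref{top}. Since $r_1$ is arbitrary, $\Lambda_0(p)\to1$. \done

\section{The life span --- Proof of Theorem 1.1}

\begin{Lemma}\label{all}
If the datum is close enough to $(g_{S^2},0)$, then every point with $\frac34\le t<T$ and $2\pi t\le\ell$ is tame. \fin
\end{Lemma}

\pf Fix $t'\in(\frac34,1)$. As the datum tends to $(g_{S^2},0)$, the solution exists on $[0,t']$ and tends to (\ref{round}). So $\Lambda_0\to1/t\le\frac43$ uniformly for $\frac34\le t\le t'$. If the lemma failed along a sequence of data, continuity would give points with $\Lambda_0=2$ and $2\pi t\le\ell$, and their times would tend to $1$. This contradicts Lemma \ref{close}. \done

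We now fix $t_1<1$ close to $1$, and then a neighbourhood of $(g_{S^2},0)$, such that $t_1<\min(T,\ell/2\pi)$ and all the terms $o(1)$ are as small as we need for
\begin{equation}\label{range}
t_1\le t<T,\qquad2\pi t\le\ell .
\end{equation}
In this range Lemmas \ref{sign} and \ref{close} give
\begin{equation}\label{lower}
\ell-2\pi t\le CuP_0^2\le Cu^{2/3}.
\end{equation}
If $u(p)\ge\eta>0$, then $\Lambda$ is bounded in terms of $\eta$. By (\ref{tame}) and Lemma \ref{reg}, the function $h$ in (\ref{fp}) is then bounded in $C^2([0,1])$ and decays exponentially. Thus, in the range (\ref{range}),
\begin{equation}\label{bbound}
u(p)\ge\eta\quad\Longrightarrow\quad|b(p)|\le C(\eta).
\end{equation}

The following lemma gives an upper bound for $u$ at suitable points.

\begin{Lemma}\label{tan}
Let $p$ lie in the range (\ref{range}). If $C_p$ has a unit tangent vector in common with a minimizing orbit $\gamma$, then the $C^1$-distance between the two curves is $O(m)$, and
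\begin{equation}\label{exact}
\ell-2\pi t=(\pi+o(1))\,u\,P_0Q_0 .
\end{equation}
\fin
\end{Lemma}

\pf Let $y(s)$ be the signed distance from $C_p(s)$ to $\gamma$, positive on the left of $\gamma$. In Fermi coordinates along $\gamma$,
\begin{equation}\label{fermi}
y''+\K y=\hat\kappa+O(y^2+y'^2).
\end{equation}
Since $y=y'=0$ at some point $\sigma=\sigma_0$, we get $|y|+|y'|\le Cm$. Put $f=y'Y-yY'$. Then $y=\det(f,Y)$ and $f'=(y''+\K y)Y$. Apply (\ref{second}) at $\gamma$. By (\ref{act}) and (\ref{index}),
\[
\ell-2\pi t=-\frac12\int(y'^2-\K y^2)\,ds+O(m^3)=\frac12\int\det(f,df)+O(m^3).
\]
By (\ref{Ftau}) and (\ref{fermi}), $df=F_\tau\,d\sigma+O(m^2)\,ds$. By (\ref{msmall}), $m^2=o(\sqrt u)$ and $m^3=o(u)$. So (\ref{shape}) shows that
\[
u^{-1/2}S_0^{-1}f=(\sin\sigma-\sin\sigma_0,\ \cos\sigma_0-\cos\sigma)+o(1)
\]
in $W^{1,1}([\sigma_0,\sigma_0+2\pi])$. This circle encloses the area $\pi$, and (\ref{exact}) follows. \done

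\noindent\textbf{Proof of Theorem 1.1.} Suppose that $2\pi T<\ell$. By (\ref{lower}), $u$ is bounded below on $[t_1,T)\times S^2$, and by tameness $u\le1$ there. By (\ref{bbound}), $b$ is bounded. Lemma \ref{cont} and the local existence theorem continue the solution beyond $T$, a contradiction.

Suppose that $2\pi T>\ell$, and put $t=\ell/2\pi$. Let $\gamma$ be a minimizing orbit, and let $x$ be a point of the curve $\gamma_t$ of Lemma \ref{orb}. By the definition of $\gamma_t$, the curve $C_{(t,x)}$ has a tangent vector in common with $\gamma$. Then (\ref{exact}) gives $u(t,x)=0$, again a contradiction. Hence $2\pi T=\ell$. \done

\section{Formation of singularities --- Proof of Theorems 1.2 and 1.3}

\noindent\textbf{Proof of Theorem 1.2.} We first prove (I). By (\ref{bbound}), for each $\eta>0$ the function $\max(u,\eta)$ is Lipschitz in $t$, uniformly in $x$. So $u(t,\cdot)$ converges uniformly as $t\to T$. Near a point where $u_T>0$, both $\ln u$ and $b$ are bounded, and Lemma \ref{cont} applies.

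We next prove (II). Let $\gamma$ be a minimizing orbit. By (\ref{lower}) and (\ref{exact}),
\begin{equation}\label{along}
C^{-1}(T-t)^{3/2}\le u\le3(T-t)\quad\text{on }\gamma_t,\qquad t_1\le t<T .
\end{equation}
By Lemma \ref{orb} and (\ref{red}), the $g_0$-length element of $\gamma_t$ is $\sqrt u\,\psi^2$ times that of $\gamma$. So the $g_0$-length of $\gamma_t$ tends to zero. Its points move with $g_0$-speed $u^{-1/2}\le C(T-t)^{-3/4}$, which is integrable. Hence $\gamma_t$ shrinks to a point $x_\gamma$, and $u_T(x_\gamma)=0$.

Conversely, let $u_T(x)=0$. For $t\ge t_1$ the curves $C_{(t,x)}$ are graphs over the equator of $x$, and by Lemma \ref{bform} they move strictly to the right. Along them $\hat\kappa\to0$ as $t\to T$. So they converge in $C^1$ to a simple closed orbit $\gamma(x)$, which they never meet. By (\ref{act}) this orbit is minimizing.

We claim that $x_{\gamma(x)}=x$. Write $\gamma=\gamma(x)$. For $t\ge t_1$ we have $x\notin\gamma_t$, since $C_{(t,x)}$ misses $\gamma$. By Lemmas \ref{top} and \ref{tan}, $\gamma_t$ stays in the hemisphere centred at $x$. If the neighbourhood of data is small enough, $\gamma_{t_1}$ is close to the corresponding curve of the round solution, which is the circle of radius $\arccos t_1$ about $x$. Thus $\gamma_t$ winds once around $x$ for all $t\ge t_1$, and it can only shrink to $x$.

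Finally, $\gamma(x_\gamma)=\gamma$ for every minimizing orbit $\gamma$. Indeed, choose $x_t\in\gamma_t$. Then $x_t\to x_\gamma$, and $C_{(t,x_t)}\to\gamma$ by Lemma \ref{tan}. For fixed $t'\in[t_1,t)$, the curve $C_{(t',x_t)}$ lies to the left of $C_{(t,x_t)}$. Letting $t\to T$ and then $t'\to T$, we see that $\gamma(x_\gamma)$ does not cross $\gamma$. By the remark at the beginning of Section 3, the two orbits coincide. This proves (II).

It remains to prove (III). If all orbits are simple and closed, they form a connected family of critical points of $\A$, so they are all minimizing. Then Lemma \ref{tan} applies at every point, and $u_T\equiv0$. Conversely, let $u_T\equiv0$. For each $t$, a given unit vector of $g_0$ is tangent to some curve $C_{(t,x_t)}$. Along these curves $\hat\kappa\to0$, so a subsequence converges to a simple closed orbit with the given tangent vector. \done

\noindent\textbf{Proof of Theorem 1.3.} Nondegenerate closed orbits are isolated, and a limit of minimizing orbits of converging data is minimizing. This gives openness, and by Theorem \ref{t2} it shows that $u_T$ has finitely many zeros.

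For density, let $\gamma$ be minimizing. Take a smooth function $\varphi\ge0$ which vanishes only on $\gamma$ and equals the squared distance to $\gamma$ near it. Replace $g_0$ by $(1+\varepsilon\varphi)g_0$ and $b_0$ by $b_0/(1+\varepsilon\varphi)$. This leaves the form $b_0\,dA$ unchanged and preserves the condition $b_0=0$. The curve $\gamma$ remains an orbit of action $\ell$, and the action of every curve not contained in $\gamma$ increases. In the notation of Lemma \ref{mp}, with the superscript $\varepsilon$ for the new datum,
\[
\mathcal L^\varepsilon(q)\ge\A^\varepsilon(q,c(q),y^\varepsilon(q))\ge\A(q,c(q),y^\varepsilon(q))\ge\mathcal L(q)\ge\ell .
\]
So the new minimizing orbits are $\gamma$ and possibly its reverse. Along them $\K$ has decreased by the constant $\varepsilon$, and hence they are nondegenerate for small $\varepsilon>0$.

Now fix a datum whose minimizing orbits are nondegenerate, and let the constants depend on it. Consider points $p$ with $t\to T$ and $u(p)\to0$. Such points exist on each $\gamma_t$, and they include the minimum points of $u(t,\cdot)$. Each curve $C_p$ is then close to a minimizing orbit $\gamma$. By (\ref{fermi}) and nondegeneracy, their $C^1$-distance is $O(m)$. So $h_1$ and $h_2$ differ by $O(m)$ from the corresponding numbers for $\gamma$, taken at the nearest base point.

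By (\ref{hd}) the numbers for $\gamma$ are nonnegative, and by nondegeneracy they are positive. Thus the eigenvalues of the linearized Poincar\'e map are $e^{\pm2\pi i\nu_\gamma}$, where $\nu_\gamma$ is slightly smaller than $1$ and
\[
\sqrt{h_1h_2}=1-\nu_\gamma+O(m).
\]
Since $m\tau_0\to0$, (\ref{PQ}) shows that $P_0$ and $Q_0$ are both comparable to $e^{(1-\nu_\gamma)\tau_0}=u^{-(1-\nu_\gamma)/2}$. Now (\ref{lower}) gives $T-t\le Cu^{\nu_\gamma}\le Cu^\nu$, while (\ref{exact}) gives $u^{\nu_\gamma}\le C(T-t)$ on $\gamma_t$. This proves (\ref{rate}).

Finally, $u_{tt}=-Ru$. If $R\ge-a^2$ for a constant $a>0$, then $u_{tt}\le a^2u$. Since $u>0$ on $[0,T)$ and $u(0,\cdot)=1$, the maximum principle would give
\[
u\ge\frac{\sinh a(T-t)}{\sinh aT}.
\]
This contradicts (\ref{rate}), because $\nu<1$. \done

\begin{thebibliography}{99}

\bibitem{abhs} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \textit{A systolic inequality for geodesic flows on the two-sphere}, Math. Ann. \textbf{367} (2017), 701--753.

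\bibitem{al} S. Alinhac, \textit{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. \textbf{149} (1999), 97--127.

\bibitem{bk} G. Benedetti and J. Kang, \textit{On a systolic inequality for closed magnetic geodesics on surfaces}, J. Symplectic Geom. \textbf{20} (2022), 99--134.

\bibitem{bp} J. Bohr and G. P. Paternain, \textit{Zoll magnetic structures and ruled surfaces}, arXiv:2606.25173.

\bibitem{ch} D. Christodoulou, The Formation of Shocks in 3-Dimensional Fluids, European Mathematical Society, Z\"urich, 2007.

\bibitem{ck} C. B. Croke and M. G. Katz, \textit{Universal volume bounds in Riemannian manifolds}, Surveys in Differential Geometry (2003), arXiv:math/0302248.

\bibitem{kl} D.-X. Kong and K. Liu, \textit{Wave character of metrics and hyperbolic geometric flow}, J. Math. Phys. \textbf{48} (2007), 103508.

\bibitem{klw} D.-X. Kong, K. Liu and Y.-Z. Wang, \textit{Life-span of classical solutions to hyperbolic geometric flow in two space variables with slow decay initial data}, arXiv:1004.2756.

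\bibitem{klx} D.-X. Kong, K. Liu and D.-L. Xu, \textit{The hyperbolic geometric flow on Riemann surfaces}, arXiv:0709.1607.

\bibitem{lm1} C. LeBrun and L. J. Mason, \textit{Zoll manifolds and complex surfaces}, J. Differential Geom. \textbf{61} (2002), 453--535.

\bibitem{lm2} C. LeBrun and L. J. Mason, \textit{The Einstein--Weyl equations, scattering maps, and holomorphic disks}, arXiv:0806.3761.

\bibitem{ms} S. V. Manakov and P. M. Santini, \textit{The dispersionless 2D Toda equation: dressing, Cauchy problem, longtime behavior, implicit solutions and wave breaking}, arXiv:0810.4676.

\bibitem{mrrs} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \textit{On the implosion of a compressible fluid II: singularity formation}, Ann. of Math. \textbf{196} (2022), 779--889.

\bibitem{tt} K. Takasaki and T. Takebe, \textit{SDiff(2) Toda equation --- hierarchy, tau function, and symmetries}, Lett. Math. Phys. \textbf{23} (1991), 205--214.

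\bibitem{w} R. S. Ward, \textit{Einstein--Weyl spaces and $SU(\infty)$ Toda fields}, Class. Quantum Grav. \textbf{7} (1990), L95--L98.

\end{thebibliography}
\end{document}
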